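\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Ell}{\mathcal{E}ll}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Ab}{\mathcal{A}b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{thmM}{Theorem \ref{MainThm}}
\newtheorem*{thmC}{Theorem \ref{thm:connected}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
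\title[Equivariant TMF and the $2$-type]{Equivariant Topological Modular Forms and the $2$-Type of a Compact Lie Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Genuine equivariant topological modular forms assign a ring spectrum $\TMF^G$ to every compact Lie group $G$. We show that $\TMF^G$ depends only on the second Postnikov section of $BG$. For connected $G$ it is a sum of suspensions of $\TMF$ which can be read off from $\pi_1G$; for instance, $\TMF^{PU(n)}$ is free of rank $n$. Each twisted sector that we need has a ramified Galois cover by an abelian scheme, and Grothendieck--Serre duality for this cover shows that a transfer map hits the unit. This settles the problem at supersingular curves, and isogenies carry the result to all other curves.
\end{abstract}

\maketitle

\section{Introduction}

The equivariant $K$-theory of a point is the representation ring, a very fine invariant of a compact Lie group $G$. Its elliptic analogue was introduced over the complex numbers by Grojnowski \cite{Gr}. An integral theory was outlined by Lurie \cite{Survey} and constructed by Gepner and Meier \cite{GM}. Applied to the universal elliptic curve, it produces an $E_\infty$-ring $\TMF^G$ of equivariant topological modular forms, and the first problem one meets is to compute this ring.

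Gepner and Meier solve the problem for tori, starting from $\TMF^{\T}\simeq\TMF\oplus\Sigma\TMF$ for the circle $\T$. They conjecture that $\TMF^G$ is always a dualizable $\TMF$-module, and have since announced a proof (see \cite[Fact 2.10]{LTY}). Finite groups belong to Lurie's tempered cohomology \cite{EllIII}, and cyclic groups are studied in detail in \cite{LTY}. The groups $U(n)$, $SU(n)$ and $Sp(n)$, which are governed by symmetric powers and projective spaces, appear in the work of Lin and Yamashita \cite{LY}. Lin and Meier have announced work on connected groups, which we have not seen. In general there are two obstacles. One cannot average over the Weyl group at the primes dividing its order. Moreover, commuting pairs which lie in no torus give additional components, the twisted sectors, and these collide in positive characteristic.

A similar situation occurs in Stojanoska's proof that $Tmf[1/2]$ is Anderson self-dual \cite{St}. She passes to a ramified Galois cover of the moduli stack, on which Serre duality is explicit. She then returns by showing that the norm map is an equivalence, although the order of the Galois group is not invertible. We also pair duality with a norm, for the twisted sectors and in the opposite order: duality for the cover is what shows that the norm, here a transfer, hits the unit.

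Let $P$ be the second Postnikov section of $BG$, so that $\pi_1P=\pi_0G$ and $\pi_2P=\pi_1G$. It defines an orbispace $\underline P$, recalled in Section \ref{sec:ell}, whose elliptic cohomology we denote by $\TMF(\underline P)$. We prove the following.

\begin{thmM}
For every compact Lie group $G$, the natural map $\TMF(\underline P)\to\TMF^G$ is an equivalence of $E_\infty$-rings.
\end{thmM}

For connected groups the source of this map can be calculated.

\begin{thmC}
Let $G$ be a connected compact Lie group with $\pi_1G\cong\Z^d\oplus Z$, where $Z$ is finite. Then there is an equivalence of $\TMF$-modules
\[ \TMF^G\simeq\bigoplus_{j=0}^d\bigl(\Sigma^j\TMF\bigr)^{\oplus\, |Z|\binom dj}. \]
\end{thmC}

No prime is inverted in either statement. Both rest on Theorem \ref{thm:inflation}, which says that dividing $G$ by a simply connected normal subgroup does not change $\TMF^G$. The duality argument proves this when the quotient is finite abelian of order prime to the residue characteristic. At a supersingular curve no other quotients matter, and isogenies take care of the ordinary curves.

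Several ingredients have earlier sources. Splitting by a transfer from a torus is Atiyah's method in $K$-theory \cite{At}, and Ganter \cite{Ga} studied this transfer in complex elliptic cohomology. Our algebro-geometric input is Looijenga's theorem \cite{Lo}, in the characteristic-free form that Davis \cite{Da} proved by the method of Friedman and Morgan \cite{FM}. Section \ref{sec:pairs} adapts ideas of Schweigert \cite{Sc} and Borel--Friedman--Morgan \cite{BFM}. The use of isogenies follows the pattern of Hecke orbit arguments such as \cite{Ch}.

\section{Equivariant Elliptic Cohomology}\label{sec:ell}

This section collects the facts that we quote. Subgroups are closed, $G^0$ is the identity component of $G$, and simply connected groups are understood to be connected.

\subsection{Orbispaces}
Elliptic cohomology only sees abelian groups. We therefore take an \emph{orbispace} to be a presheaf of spaces on the global orbit $\infty$-category of abelian compact Lie groups $A$. A compact Lie group $G$ defines the orbispace $\bB G\colon A\mapsto\Hom(A,G)_{hG}$, and a $G$-space $X$ defines an orbispace $X/\!/G$. A space $P$ defines $\underline P\colon A\mapsto\Map(BA,P)$. The functor $P\mapsto\underline P$ preserves limits, and there is a natural map $\bB G\to\underline{BG}$.

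\begin{enumerate}
\item[(O1)] If $G^0$ is abelian, then $\bB G\to\underline{BG}$ is an equivalence \cite{Re}.
\item[(O2)] If $G\to Q$ is surjective and $K\to Q$ is any homomorphism, then $\bB(K\times_QG)\simeq\bB K\times_{\bB Q}\bB G$.
\end{enumerate}
The second statement holds because spaces of homomorphisms are disjoint unions of conjugation orbits, so that $\Hom(A,G)\to\Hom(A,Q)$ is a fibration.

\subsection{The Cohomology Theory}
Let $\M$ be the moduli stack of smooth elliptic curves. With its sheaf $\OO^{top}$, it classifies oriented spectral elliptic curves. A \emph{chart} is the ring of sections of $\OO^{top}$ over a connected affine scheme \'etale over $\M$. A \emph{stalk} is the \'etale stalk of $\OO^{top}$ at a point of $\M(\overline{\F}_\ell)$, for some prime $\ell$. Throughout, $R$ is a chart or a stalk, so $R_0=\pi_0R$ is a regular domain of characteristic zero. We write $\E$ for the oriented curve over $R$, and $C$ for the underlying curve over $R_0$.

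For abelian $A$, the spectral scheme $\E_A=\Hom(\widehat A,\E)$ is flat over $R$, with underlying scheme $C_A=\Hom(\widehat A,C)$. A character $\chi$ of $A$ gives a map $\chi\colon\E_A\to\E$. We use the following results of \cite{GM} and \cite{GLP}, all of which are natural in $R$.

\begin{enumerate}
\item[(E1)] The assignment $\bB A\mapsto\E_A$ is a functor, natural for homomorphisms of oriented curves. For an orbispace $X$ one puts
\[ R(X)=\lim_{\bB A\to X}\Gamma(\E_A,\OO). \]
We write $R_G(X)=R(X/\!/G)$ and $R^G=R(\bB G)$. The limit defining $R_G(X)$ may be taken over the abelian orbits $G/A\to X$. In particular $R_G(X)\simeq R_G(X\times E\Ab)$, where $\Ab$ is the family of abelian subgroups.
\item[(E2)] The theories $R_G$ are represented by genuine commutative ring $G$-spectra, compatible with restriction and inflation. (The global ring spectrum of \cite{GLP} is defined on abelian groups; one right induces it to all compact Lie groups.)
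\item[(E3)] For abelian $A$, the restriction of $R_A$ to finite $A$-spectra is the global sections of an exact contravariant functor $\Ell_A$ with values in quasi-coherent sheaves on $\E_A$. It sends $A/B_+$ to the direct image of $\OO_{\E_B}$. For a character $\chi$,
\[ \Ell_A(X\wedge S^{-\chi})\simeq\Ell_A(X)\otimes\chi^*\OO_{\E}(0), \]
where $\OO_\E(0)$ is the line bundle of the zero section. The Euler class $e_\chi\colon S^{-\chi}\to S^0$ corresponds to its canonical section.
\end{enumerate}

We write $\OO(X)$ and $\OO^G$ for the sheaves $R\mapsto R(X)$ and $R\mapsto R^G$ on $\M$. Their global sections are $\TMF(X)$ and $\TMF^G$. By (E3), the geometric fixed points for an abelian group are
\begin{equation}\label{eq:geom}
\Phi^AR_A\simeq\operatorname*{colim}_{I}\Gamma\Bigl(\E_A\setminus\bigcup_{\chi\in I}\ker\chi,\ \OO\Bigr),
\end{equation}
where $I$ runs over the finite sets of nontrivial characters.

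\subsection{Torsion Points}\label{sec:torsion}
Let $\Omega$ be an algebraic closure of the fraction field of $R_0$, and fix an isomorphism $C(\Omega)_{tors}\cong\T_{tors}\times\T_{tors}$. This identifies the torsion points of $C_A(\Omega)$ with the pairs of elements of finite order in $A$, naturally in $A$. If $R$ is a stalk of residue characteristic $\ell$, then a pair of order prime to $\ell$ extends uniquely to a section of $C_A$ over $R_0$. If in addition $A$ is finite of order prime to $\ell$, then $C_A$ is the disjoint union of these sections. In that case $R^A\simeq\prod_{z\in A\times A}R$, and we write $\epsilon_z\in\pi_0R^A$ for the idempotent of the factor $z$.

\section{Commuting Pairs}\label{sec:pairs}

In this section we fix an extension of compact Lie groups
\[ 1\to N\to G\to A\to 1, \]
where $N$ is simply connected and $A$ is a finite abelian group generated by a pair $z=(a,b)$. Let $\VV\subset G\times G$ be the space of commuting pairs lying over $z$. We will repeatedly use Borel's theorem that the fixed group of any automorphism of a simply connected compact Lie group is connected \cite[Th\'eor\`eme 3.4]{Bo}.

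\begin{lemma}\label{lem:cartan}
The space $\VV$ is nonempty. If $(x,y)\in\VV$ and $T$ is a maximal torus of the centralizer $Z_N(x,y)$, then every point of $\VV$ is $N$-conjugate to a point of $xT\times yT$.
\end{lemma}
\begin{proof}
Let $G_a$ and $G_b$ be the components of $G$ over $a$ and $b$, and give $G$ a bi-invariant metric. The space of $N$-conjugacy classes in $G_a$ is the alcove of a twisted affine Weyl group \cite{Me}, a compact convex polytope. Its quotient metric is the Euclidean one, because the alcove lies in a flat which meets all classes orthogonally. Since $A$ is abelian, conjugation by the elements of $G_b$ induces a single isometry of the alcove. The fixed set of this isometry is nonempty and convex.

An element $x\in G_a$ commutes with some element of $G_b$ exactly when its class is fixed. In that case such elements form a coset of the connected group $Z_N(x)$. So the compact space $\VV$ maps onto the fixed set with connected fibers. It is therefore nonempty and connected.

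Let $\Sigma(x,y)$ be the union of the $N$-conjugates of $xT\times yT$. It is closed and does not depend on the choice of $T$. If $(x',y')\in xT\times yT$, then $T$ has the same centralizer in $Z_N(x',y')$ as in $Z_N(x,y)$, so it is a maximal torus of both. Hence the sets $\Sigma(x,y)$ partition $\VV$.

The closed abelian group generated by $T$, $x$ and $y$ has identity component $T$. Thus each $\Sigma(x,y)$ contains a pair of elements of finite order. Such pairs fall into countably many conjugacy classes, so the partition is countable. By Sierpi\'nski's theorem, a partition of a continuum into countably many closed sets has only one member.
\end{proof}

Now fix a prime $\ell$ which does not divide $|A|$. Call a pair $(x,y)\in\VV$ \emph{tame} if $x$ and $y$ have finite order prime to $\ell$. Tame pairs exist: take a pair of finite order and pass to the prime-to-$\ell$ parts. For a tame pair we put
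\[ L=Z_N(x,y),\qquad M=L^0,\qquad H=T\cdot\langle x,y\rangle . \]

\begin{lemma}\label{lem:torsion}
For a tame pair, $|\pi_0L|$ is prime to $\ell$. If $M$ is semisimple, then $|\pi_1M|$ is also prime to $\ell$.
\end{lemma}
\begin{proof}
Let $u\in L$ have $\ell$-power order. Then $x$ and $u$ are powers of $xu$. So $Z_L(u)$ is the fixed group $K^y$ of $y$ acting on the connected group $K=Z_N(xu)$. The universal cover $\widetilde K$ is the product of a vector space and a simply connected compact group, so $\widetilde K^y$ is connected. The exact sequence
\[ \widetilde K^y\to K^y\to H^1(\langle y\rangle,\pi_1K) \]
shows that $\pi_0Z_L(u)$ is killed by the order of $y$. Taking $u=1$ gives the first claim.

Suppose that $M$ is semisimple and that $c\in\pi_1M\subset\widetilde M$ has order $\ell$. By Got\^o's theorem \cite{Go}, $c$ is a commutator $[\tilde u,\tilde v]$ in $\widetilde M$. The images $u,v\in M$ commute. Taking the commutator with $\tilde v$ maps the closure of $\langle u\rangle$ homomorphically onto $\langle c\rangle$. We may therefore replace $u$ by an element of $\ell$-power order, keeping a commutator of order $\ell$. Taking the commutator with $\tilde u$ then gives a homomorphism $\pi_0Z_M(u)\to\pi_1M$ whose image contains an element of order $\ell$. But $\pi_0Z_M(u)$ is a subgroup of $\pi_0Z_L(u)$, a contradiction.
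\end{proof}

The identity component of the normalizer $N_G(H)$ centralizes $H$, so it equals $T$. Hence $N_G(H)/H$ is finite. Let $W\subset N_G(H)/H$ be the stabilizer of the pair $(xT,yT)$ of components of $H$. The Weyl group $W_M$ of $M$ is a subgroup of $W$. Note that $T$, $H$ and $W$ do not change if we replace $(x,y)$ by another tame pair in $xT\times yT$.

\begin{proposition}\label{prop:goodpair}
There is a tame pair for which $M$ is semisimple and both $|\pi_1M|$ and $[W:W_M]$ are prime to $\ell$.
\end{proposition}
\begin{proof}
Start with any tame pair, and choose $m$ prime to $\ell$ with $x^m=y^m=1$. The group $W$ acts on the set of pairs in $xT\times yT$ that are killed by $m$. This set has $m^{2\dim T}$ elements, so a Sylow $\ell$-subgroup of $W$ fixes one of them. Take that pair as $(x,y)$. Since $G=N\cdot\langle x,y\rangle$, its stabilizer in $W$ is the image of $N_L(T)$. The index of $W_M$ in this stabilizer divides $|\pi_0L|$. By Lemma \ref{lem:torsion}, $[W:W_M]$ is prime to $\ell$.

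Suppose that the central torus $T'$ of $M$ is nontrivial. Since $N$ has finite center, some character $\chi$ of $H$ occurring in the complexified Lie algebra of $N$ is nontrivial on $T'$. Choose $s,t\in T'$ of finite order prime to $\ell$ with $\chi(xs)=\chi(yt)=1$. The centralizer of the tame pair $(xs,yt)$ contains $M$, and its Lie algebra also contains the weight $\chi$. So this replacement increases $\dim M$, and it can only enlarge $W_M$. After finitely many steps $M$ is semisimple, and Lemma \ref{lem:torsion} applies once more.
\end{proof}

\section{Duality for the Weyl Cover}\label{sec:duality}

This section contains only ordinary algebraic geometry. Let $M$ be a connected semisimple compact group with maximal torus $T$ and Weyl group $W_M$. On the abelian scheme $C_T$ we have the relatively ample divisor
\[ D_M=\sum_{\alpha>0}\ker(\alpha\colon C_T\to C), \]
where the sum is over the positive roots. For a rational function $f$ on $C_T$, put $\Tr f=\sum_{w\in W_M}w^*f$.

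\begin{thm}[{Looijenga \cite{Lo}, Davis \cite[Theorems 1.0.1 and 1.0.7]{Da}}]\label{thm:looijenga}
Let $M$ be simple and simply connected, and let $C$ be an elliptic curve over an algebraically closed field of any characteristic. There is an ample $W_M$-linearized line bundle $\Theta$ on $C_T$ such that the $W_M$-invariants in $\bigoplus_{n\ge0}H^0(C_T,\Theta^n)$ form a polynomial ring.
\end{thm}

We combine this with Grothendieck--Serre duality for the quotient map, whose dualizing sheaf can be written down.

\begin{lemma}\label{lem:different}
In the situation of Theorem \ref{thm:looijenga}, let $\varpi\colon C_T\to C_T/W_M$ be the quotient map. Then $f\mapsto\Tr(f\cdot-)$ is an isomorphism
\[ \varpi_*\OO(D_M)\cong\mathcal{H}om(\varpi_*\OO,\OO). \]
\end{lemma}
\begin{proof}
Both sheaves are reflexive, so we must show that $D_M$ is the different of $\varpi$. Let $\xi$ be a point of codimension one. The fixed scheme of $w\in W_M$ is $\ker(1-w)$, whose codimension is the rank of $1-w$. Two distinct reflections have a common fixed scheme of codimension two. So the inertia group of $\xi$ is either trivial or generated by a single reflection $s_\alpha$.

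In the first case $\varpi$ is \'etale at $\xi$. In the second, the different is that of $\OO_\xi$ over its $s_\alpha$-invariants, over which $\OO_\xi$ is free on a basis $1,\theta$. It is therefore generated by $\theta-s_\alpha\theta$, which also generates the ideal of the fixed scheme of $s_\alpha$. Now $1-s_\alpha=\alpha^\vee\circ\alpha$. As $M$ is simply connected, $\alpha^\vee$ is part of a basis of the cocharacter lattice, so $\alpha^\vee\colon C\to C_T$ is a closed immersion. Hence the fixed scheme is $\ker\alpha$.
\end{proof}

\begin{proposition}\label{prop:traceone}
Let $R$ be a chart or a stalk, and suppose that $|\pi_1M|$ is invertible in $R_0$. Then there is an $f\in H^0(C_T,\OO(D_M))$ with $\Tr f=1$.
\end{proposition}
\begin{proof}
First let $M$ be simple and simply connected. For a section $f$ of $\OO(D_M)$, the function $\Tr f$ has no pole on the generic fiber, by Lemma \ref{lem:different}. Since $C_T$ is regular and $D_M$ has no vertical component, it has no pole at all. So $\Tr$ is a linear map $H^0(C_T,\OO(D_M))\to R_0$. Its formation commutes with base change, because ample line bundles on abelian varieties have no higher cohomology. It thus suffices to prove that it is surjective over an algebraically closed field.

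A regular ring containing a field is a direct summand of every module-finite extension ring \cite{Ho}. Apply this to the ring of invariants in Theorem \ref{thm:looijenga}. The degree zero component of a retraction is again a retraction, and it sheafifies to a retraction $\varpi_*\OO\to\OO$. By Lemma \ref{lem:different} this has the form $\Tr(f\cdot-)$, and then $\Tr f=1$.

For a product of such groups, multiply the functions obtained for the factors. In general, let $\widetilde M$ be the universal cover of $M$, with maximal torus $\widetilde T$. The map $\rho\colon C_{\widetilde T}\to C_T$ is $W_M$-equivariant and finite \'etale of degree $|\pi_1M|^2$, and $\rho^*D_M=D_{\widetilde M}$. Take the trace along $\rho$ of a function that works for $\widetilde M$, and divide by the degree.
\end{proof}

\begin{rem}
Take $M=SU(2)$ and the curve $v^2+v=u^3$ in characteristic two. Then $D_M$ is four times the origin, and $f=v$ has $\Tr f=v+(v+1)=1$. Allowing poles along the ramification divisor makes up for not being able to divide by $|W_M|$.
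\end{rem}

\section{The Transfer}\label{sec:transfer}

Next we lift the trace of the previous section to a transfer map. We keep the notation of Section \ref{sec:pairs} and treat two cases at once.
\begin{enumerate}
\item[(i)] The ring $R$ is a chart, $G=N$, and $x=y=1$. Here $M=N$, $H=T$, $W=W_M$ and $\epsilon_z=1$.
\item[(ii)] The ring $R$ is a stalk of residue characteristic $\ell\nmid|A|$, and $(x,y)$ is chosen as in Proposition \ref{prop:goodpair}.
\end{enumerate}
We regard $\epsilon_z$ as an element of $\pi_0R^G$ by inflation, and call $\epsilon_zR^G$ the \emph{sector} of $z$.

Let $Y\subset C_H$ be the fiber of $C_H\to C_{\pi_0H}$ over the section $(xT,yT)$. It is open and closed, and we write $\Y\subset\E_H$ for the corresponding spectral scheme. The group $W$ acts on $Y$. Translation by the section $(x,y)$ identifies $Y$ with $C_T$, compatibly with the action of $W_M$.

Since $(xT,yT)$ generates $\pi_0H$, we have $C_B\cap Y=\emptyset$ whenever $T\subset B\subsetneq H$. A character of $H$ which is nontrivial on $T$ is nonconstant on $Y$. It follows that the generic point $\eta$ of $Y$ lies on no $C_B$ with $B\subsetneq H$.

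Let $\tau$ be the tangent representation of $G/H$ at the identity coset. Then $\tau^H=0$, because $T$ is a maximal torus of $L$. Write $\tau=\tau^T\oplus\chi_1\oplus\dots\oplus\chi_r$, where the $\chi_j$ are complex characters which are nontrivial on $T$, and put
\[ D=\sum_j\ker(\chi_j|_Y),\qquad \LL=\Ell_H(S^{-\tau})|_\Y . \]

\begin{lemma}\label{lem:ample}
We have $D\ge D_M$. Division by the Euler class $e_\tau$ identifies $\pi_*\LL$ with $\OO(D)\otimes\pi_*R$, and the edge map
\[ \pi_*\Gamma(\Y,\LL)\to H^0(Y,\OO(D))\otimes_{R_0}\pi_*R \]
is an isomorphism.
\end{lemma}
\begin{proof}
Up to sign, the positive roots of $M$ occur among the $\chi_j$, as characters trivial on $x$ and $y$. This gives $D\ge D_M$. The isotropy groups of the unit sphere in $\tau^T$ are proper subgroups containing $T$, so the Euler class of $\tau^T$ is invertible over $Y$. The description of $\pi_*\LL$ now follows from (E3). Since $N$ has finite center, the map $(\chi_j)\colon Y\to C^r$ is finite. So $D$ is relatively ample, and $\OO(D)$ has no higher cohomology.
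\end{proof}

The Pontryagin--Thom map $S^0\to G_+\wedge_HS^{-\tau}$ induces an $R^G$-linear transfer from the $R_H$-cohomology of $S^{-\tau}$ to $R^G$. On the summand corresponding to $Y$, it is a map
\[ \tr\colon\Gamma(\Y,\LL)\to\epsilon_zR^G. \]
The next lemma is the usual fixed point formula.

\begin{lemma}\label{lem:formula}
Let $s\in\pi_0\Gamma(\Y,\LL)$, and let $f=s/e_\tau$ be the corresponding rational function. The restriction of $\tr(s)$ to $Y$ is the function $\sum_{w\in W}w^*f$.
\end{lemma}
\begin{proof}
It is enough to compare the two at $\eta$. The exact functor $X\mapsto\Ell_H(X)_\eta$ kills all proper orbits, so it factors through the geometric fixed point functor $\Phi^H$. The $H$-fixed set of $G/H$ is the finite set $N_G(H)/H$. On geometric fixed points, the Pontryagin--Thom map becomes the diagonal map from $S^0$ to a wedge of copies of $S^0$ indexed by this set. The summand of $gH$ contributes the restriction of $s$ to that point divided by the Euler class of the tangent space there, which is the conjugate of $s/e_\tau$ by $g$. As $s$ is supported on $Y$, this conjugate vanishes on $Y$ unless $gH\in W$.
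\end{proof}

\begin{thm}\label{thm:norm}
In both cases there is a class $s\in\pi_0\Gamma(\Y,\LL)$ whose transfer is a unit of $\pi_0(\epsilon_zR^G)$.
\end{thm}
\begin{proof}
Choose $f$ as in Proposition \ref{prop:traceone}. By Lemma \ref{lem:ample}, it equals $s/e_\tau$ for some $s$. Put $u=\tr(s)$. By Lemma \ref{lem:formula}, $u$ restricts on $Y$ to the integer $n=[W:W_M]$, which is invertible in $R_0$.

Let $B\subset G$ be abelian, and let $C_{B,z}$ be the open and closed part of $C_B$ lying over $z$. We claim that $u$ restricts to the constant function $n$ on $C_{B,z}$. This scheme is flat over $R_0$. Its fiber over $\Omega$ is reduced, and the torsion points are dense in it. So it suffices to check the claim at torsion points.

By Section \ref{sec:torsion}, such a point is a pair $(x',y')\in\VV$ of elements of finite order, and it comes from the finite subgroup $\langle x',y'\rangle$. By Lemma \ref{lem:cartan}, this subgroup can be conjugated into $H$ so that the point lands in $Y$. The class $u$ is defined on $\bB G$, so its value is unchanged by conjugation. This proves the claim.

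It follows that multiplication by $u$ is an equivalence on $\epsilon_zR^B$ for every abelian $B\subset G$. By (E1), it is an equivalence on $\epsilon_zR^G$.
\end{proof}

Theorem \ref{thm:norm} is analogous to the vanishing of the Tate spectrum in \cite{St}. It lets us carry two properties of the cover down to $G$.

\begin{cor}\label{cor:sector}
In case \textup{(ii)}, the unit map $R\to\epsilon_zR^G$ is an equivalence.
\end{cor}
\begin{proof}
The composite
\[ \epsilon_zR^G\to\Gamma(\Y,\OO)\xrightarrow{\ s\ }\Gamma(\Y,\LL)\xrightarrow{\ \tr\ }\epsilon_zR^G \]
is multiplication by the unit $\tr(s)$. By Lemma \ref{lem:ample}, the middle map factors on homotopy groups through the edge map $\pi_*\Gamma(\Y,\OO)\to H^0(Y,\pi_*\OO)=\pi_*R$. So the resulting map $\pi_*(\epsilon_zR^G)\to\pi_*R$ is injective. It is also left inverse to the unit map.
\end{proof}

The second consequence is the finiteness announced by Gepner and Meier. We need it, so we include a proof.

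\begin{cor}\label{cor:finite}
Let $K$ be any compact Lie group and let $R$ be a chart. Each $\pi_iR^K$ is finitely generated over $R_0$. Let $R\to R'$ be any map to a chart or a stalk, and give $R'$ the curve pulled back from $R$. Then $R'\otimes_RR^K\to R'^K$ is an equivalence. In particular, $\OO^K$ is quasi-coherent with coherent homotopy sheaves, and its stalks are the spectra $R'^K$.
\end{cor}
\begin{proof}
Embed $K$ in $N=SU(n)$. Then $R^K=R_N(X)$ for the finite $N$-complex $X=N/K$. Smash the Pontryagin--Thom map with $X_+$ and use the class $s$ from case (i). This exhibits $R_N(X)$ as a retract of $\Gamma(\E_T,\Ell_T(X_+)\otimes\LL)$. The image of $s$ does the same over $R'$, compatibly. By (E3), the latter spectrum is built from finitely many shifts of the sections of line bundles on the schemes $\E_B$, for $B\subset T$. These schemes are flat and proper over $R$, so both assertions hold for it. They pass to retracts.
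\end{proof}

\section{Supersingular Curves}

We can now treat arbitrary quotients, as long as the curve is supersingular.

\begin{proposition}\label{prop:ss}
Let $\pi\colon G\to Q$ be a surjection of compact Lie groups with simply connected kernel $N$. If $R$ is the stalk at a supersingular curve, then $R^Q\to R^G$ is an equivalence.
\end{proposition}
\begin{proof}
Consider the map $R_Q(X)\to R_G(X)$ of cohomology theories on $Q$-spaces. Abelian subgroups of $G$ have abelian images, so by (E1) both theories invert the map from the $Q$-space $E\Ab$ to a point. We may therefore assume that $Q=A$ is abelian.

Let $F$ be the cofiber of the map of genuine $A$-spectra $R_A\to(R_G)^N$. It is an $R_A$-module, and $F^B$ is the cofiber of $R^B\to R^{\pi^{-1}B}$. Subgroups of $A$ satisfy the descending chain condition, so by induction we may assume that $F^B=0$ for all $B\subsetneq A$. Then $F^A\simeq\Phi^AF$ is a module over $\Phi^AR_A$. By inflation, it is a module over $\Phi^{A'}R_{A'}$ for every quotient $A'$ of $A$.

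Let $\mathfrak m\subset R_0$ be the maximal ideal, with residue field $k=\overline{\F}_\ell$. By Corollary \ref{cor:finite}, $\pi_iF^A$ is finitely generated over $R_0$. By Nakayama's lemma, it suffices to show that the finite-dimensional $k$-vector space $V=\pi_iF^A/\mathfrak m$ vanishes. There are three cases.

Suppose that $A$ has the quotient $A'=\Z/\ell$. By \eqref{eq:geom}, $\pi_0\Phi^{A'}R_{A'}$ is the ring of functions on the affine scheme $C[\ell]\setminus0$. Its reduction modulo $\mathfrak m$ is zero, because the curve is supersingular. So $V=0$.

Suppose that $A$ has the quotient $A'=\T$. Then $\pi_0\Phi^{A'}R_{A'}$ is the colimit of the rings of functions on the affine schemes $C\setminus C[n]$. Every point of $C(k)$ is torsion, so the reduction modulo $\mathfrak m$ is the function field of $C_k$. This field has infinite degree over $k$, and again $V=0$.

In the remaining case, $A$ is finite of order prime to $\ell$. By \eqref{eq:geom}, $\Phi^AR_A$ is the product of the factors $\epsilon_zR^A$ for which $z$ generates $A$. So $F^A$ is the product of the corresponding spectra $\epsilon_zF^A$, and these vanish by Corollary \ref{cor:sector}.
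\end{proof}

\section{Isogenies}

An ordinary curve has nonzero points of order $\ell$ in characteristic $\ell$, and Section \ref{sec:pairs} says nothing about the sectors that they produce. We avoid these sectors by moving the curve.

Let $R$ be a stalk of residue characteristic $\ell$, and let $q\ne\ell$ be a prime. Then $\E[q]$ is \'etale over $R$, hence constant. So a subgroup of order $q$ of the closed fiber lifts to a constant subgroup of $\E$. The quotient $\E'$ by this freely acting finite group is a spectral elliptic curve. The map $\E\to\E'$ is \'etale, so it is an equivalence on formal groups, and it carries the orientation of $\E$ to an orientation of $\E'$. By (E1), we obtain maps $R^G(\E')\to R^G(\E)$ that are natural in $G$.

\begin{lemma}\label{lem:isogeny}
Given a compact Lie group $G$, the map $R^G(\E')\to R^G(\E)$ is an equivalence for all primes $q\neq\ell$ outside a finite set which depends only on $G$.
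\end{lemma}
\begin{proof}
First consider an abelian group $B\cong\T^r\times\pi_0B$ with $q\nmid|\pi_0B|$. The isogeny induces an isomorphism $C_{\pi_0B}\cong C'_{\pi_0B}$. It also induces an isomorphism on $H^*(-,\OO)$ of the curves, since its composite with the dual isogeny is $q$. By the K\"unneth formula, $H^*(C'_B,\OO)\cong H^*(C_B,\OO)$. So the lemma holds for $B$.

In general, embed $G$ in $U(n)$, and let $X$ be the flag manifold of $U(n)$. The simplicial $G$-space $X^{\bullet+1}$ realizes to $E\Ab$, so $R^G$ is the totalization of $R_G(X^{\bullet+1})$. It is now enough to show that the isotropy groups of all the $X^j$ together form finitely many conjugacy classes.

Each such group is the intersection of $G$ with several maximal tori of $U(n)$. An intersection of maximal tori is the unitary group of a commutative $*$-subalgebra of the matrix algebra. So it is conjugate to one of finitely many tori $T_\lambda$, indexed by the partitions of $n$. Our isotropy groups therefore occur in the compact $G$-manifolds $U(n)/T_\lambda$, which have finitely many orbit types.
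\end{proof}

\begin{thm}\label{thm:inflation}
Let $G\to Q$ be a surjection of compact Lie groups with simply connected kernel $N$. Then $\OO^Q\to\OO^G$ is an equivalence. Consequently, $\TMF_Q\to(\TMF_G)^N$ is an equivalence of genuine $Q$-spectra.
\end{thm}
\begin{proof}
Let $\mathcal C$ be the cofiber of $\OO^Q\to\OO^G$. By Corollary \ref{cor:finite} and periodicity, its support is closed in $\M$. By Proposition \ref{prop:ss}, the support contains no supersingular point. Suppose that it is nonempty. Then it contains an ordinary curve $C_0$ over some $\overline{\F}_\ell$. The curve $\M_{\F_\ell}$ is irreducible and has a supersingular point, so the support meets it in a finite set.

The ring $\operatorname{End}(C_0)$ is an order in an imaginary quadratic field. For each of the infinitely many primes $q\ne\ell$ that are inert in this field, choose a quotient $C_q$ of $C_0$ by a subgroup of order $q$. These curves are pairwise non-isomorphic. Indeed, an isomorphism $C_q\cong C_{q'}$ with $q\neq q'$ would give an endomorphism of $C_0$ of degree $qq'$, and $qq'$ is not a norm. So we can choose $q$ such that $C_q$ lies outside the support and Lemma \ref{lem:isogeny} applies to both $G$ and $Q$.

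Let $R$ be the stalk at $C_0$, and let $\E\to\E'$ lift $C_0\to C_q$. Since $R$ is strictly henselian, the classifying map of $\E'$ factors through a chart on which $\mathcal C$ vanishes. By Corollary \ref{cor:finite}, $R^Q(\E')\to R^G(\E')$ is an equivalence. By Lemma \ref{lem:isogeny}, so is $R^Q(\E)\to R^G(\E)$. This contradicts the choice of $C_0$.

For the last statement, apply the first to every subgroup of $Q$ and its preimage, and take global sections.
\end{proof}

\section{The $2$-Type}

The fiber of the Postnikov map $BG\to P$ is the classifying space of a simply connected group. That group need not be a subgroup of $G$, and $P$ need not be the classifying space of a Lie group. Nevertheless, the map becomes a quotient map of the kind just studied after pulling back to any abelian group.

\begin{lemma}\label{lem:pullback}
Let $A$ be abelian, and let $\bB A\to\underline P$ be any map. Then the projection $\bB A\times_{\underline P}\bB G\to\bB A$ is equivalent to the map induced by a surjection of compact Lie groups $\widetilde G\to A$ with simply connected kernel.
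\end{lemma}
\begin{proof}
Let $\overline G=G/[G^0,G^0]$, and let $Z$ be the finite group $\pi_1[G^0,G^0]$. The map $BG\to B\overline G$ factors through $P$, and the fiber of $P\to B\overline G$ is $K(Z,2)$. By (O1), the composite $BA\to P\to B\overline G$ comes from a homomorphism. Put $G'=A\times_{\overline G}G$. By (O1) and (O2),
\begin{equation}\label{eq:pb1}
\bB G'\simeq\bB A\times_{\bB\overline G}\bB G\simeq\underline{BG'}\times_{\underline{BG}}\bB G.
\end{equation}

Let $X=BA\times_PBG$. The map $X\to BG'$ has fiber $K(Z,1)$. Such fibrations and Lie group extensions of $G'$ by $Z$ are both classified by an action on $Z$ together with a class in $H^2(BG';Z)$ \cite{Wi}. So $X\simeq B\widetilde G$ for an extension $Z\to\widetilde G\to G'$. We claim that
\begin{equation}\label{eq:pb2}
\bB\widetilde G\simeq\underline{X}\times_{\underline{BG'}}\bB G'.
\end{equation}
This can be checked after pulling back along each map $\bB B\to\bB G'$ with $B$ abelian. By (O2), it then becomes (O1) for the group $B\times_{G'}\widetilde G$, whose identity component is a torus.

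Combining \eqref{eq:pb1} and \eqref{eq:pb2} gives
\[ \bB\widetilde G\simeq\underline X\times_{\underline{BG}}\bB G\simeq\bB A\times_{\underline P}\bB G. \]
The map $\widetilde G\to A$ is surjective. The classifying space of its kernel is the fiber of $BG\to P$, which is $2$-connected.
\end{proof}

\begin{thm}\label{MainThm}
For every compact Lie group $G$, the natural map $\TMF(\underline P)\to\TMF^G$ is an equivalence of $E_\infty$-rings.
\end{thm}
\begin{proof}
The presheaf $\underline P$ is the colimit of the representables $\bB A\to\underline P$. Colimits of presheaves are stable under pullback, so $\bB G$ is the colimit of the $\bB A\times_{\underline P}\bB G$. By Lemma \ref{lem:pullback} and Theorem \ref{thm:inflation}, each map $\OO^A\to\OO(\bB A\times_{\underline P}\bB G)$ is an equivalence. Taking the limit gives $\OO(\underline P)\simeq\OO^G$, and we pass to global sections.
\end{proof}

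\subsection{Connected Groups}

If $G$ is connected, then $P=K(\pi_1G,2)$, and it remains to compute the elliptic cohomology of such spaces.

We will use the K\"unneth equivalence $R(X\times X')\simeq R(X)\otimes_RR(X')$, valid whenever $R(X)$ is a perfect $R$-module. It holds when both factors are representable, and it extends one variable at a time because tensoring with a perfect module preserves limits. Note that $R^G$ is perfect, by Corollary \ref{cor:finite} and the regularity of $R_0$.

\begin{proposition}\label{prop:EM}
Let $P=K(\Z/n,2)$, where $n$ is a power of a prime $p$. Then $\OO(\underline P)$ is a free $\OO^{top}$-module of rank $n$.
\end{proposition}
\begin{proof}
We first reduce to finite groups. Let $X\subset\underline P$ consist of those maps $BA\to P$ which are null on $BA^0$. Then $X(A)\simeq\Map(B\pi_0A,P)$, so $X$ is left Kan extended from finite abelian groups.

Given a map $\bB A\to\underline P$, raising to the $n$th power on the torus factor gives a surjection $A'\to A$ such that $\bB A'\to\underline P$ lands in $X$. Let $U\subset\bB A$ be the image of $\bB A'$, that is, the realization of its \v Cech nerve. The map $\E_{A'}\to\E_A$ is faithfully flat. By (O2) and flat descent, $U\to\bB A$ is an $R$-equivalence, and it remains one after any base change. Since $U\subset X\times_{\underline P}\bB A\subset\bB A$, the second of these inclusions is also an $R$-equivalence. Hence $R(\underline P)\simeq R(X)$.

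On finite abelian groups, $A\mapsto R^A$ is the functor attached to the oriented divisible group of torsion points of $\E$ \cite[\S2.9, \S3.5]{EllIII}. So $R(X)$ is the tempered cohomology of $P$. By \cite[\S4.4]{EllIII}, it is a projective $R$-module of rank $n$. At a supersingular point of characteristic $p$, its completion is the Lubin--Tate cohomology of the space $P$ \cite[\S4.2]{EllIII}.

Let $\mathcal A$ be the dual of $\OO(\underline P)$. The addition on $P$ and the K\"unneth equivalence make $\mathcal A$ an $E_\infty$-algebra. Moreover, $\pi_0\mathcal A$ is the ring of functions on a finite flat commutative group scheme of order $n$ over $\M$. This group scheme is \'etale where $p$ is invertible. It is also \'etale at the supersingular points of characteristic $p$, since $K(2)_0K(\Z/n,2)$ is an \'etale algebra \cite{RW,HL}.

The zero locus of the discriminant is therefore a proper closed subset of the irreducible curve $\M_{\F_p}$. It has pure codimension one in $\M$, so it is empty. The stack $\M$ is simply connected (see \cite[\S10.1]{Ma}), and hence $\pi_0\mathcal A$ is a product of $n$ copies of $\OO_\M$. \'Etale algebras are determined by $\pi_0$ \cite[\S7.5]{HA}, so $\mathcal A$ is a product of $n$ copies of $\OO^{top}$. Dualizing gives the result.
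\end{proof}

\begin{thm}\label{thm:connected}
Let $G$ be a connected compact Lie group with $\pi_1G\cong\Z^d\oplus Z$, where $Z$ is finite. Then there is an equivalence of $\TMF$-modules
\[ \TMF^G\simeq\bigoplus_{j=0}^d\bigl(\Sigma^j\TMF\bigr)^{\oplus\, |Z|\binom dj}. \]
\end{thm}
\begin{proof}
By (O1), $\underline P$ is the product of $\bB\T^d$ and the orbispaces $\underline{K(\Z/n,2)}$, one for each cyclic factor of prime power order in $Z$. By Theorem \ref{MainThm}, the K\"unneth equivalence and Proposition \ref{prop:EM}, $\TMF^G$ is a sum of $|Z|$ copies of $\TMF^{\T^d}$. Gepner and Meier show that $\TMF^{\T^d}$ is the sum of the modules $\Sigma^{|I|}\TMF$ over the subsets $I\subset\{1,\dots,d\}$ \cite{GM}.
\end{proof}

In particular, the $\TMF$-linear dual of $\TMF^G$ is $\Sigma^{-d}\TMF^G$ for every connected $G$. We close with some familiar groups.

\begin{cor}
For all $n\geq1$, we have $\TMF^{PU(n)}\simeq\TMF^{\oplus n}$. For $n\ge3$,
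\[ \TMF^{SO(n)}\simeq\TMF^{\oplus2},\qquad \TMF^{O(n)}\simeq\bigl(\TMF^{\Z/2}\bigr)^{\oplus2},\qquad \TMF^{Pin^\pm(n)}\simeq\TMF^{\Z/2}. \]
\end{cor}
\begin{proof}
The groups $PU(n)$ and $SO(n)$ are covered by Theorem \ref{thm:connected}, and $Pin^\pm(n)$ by Theorem \ref{thm:inflation}. The second Postnikov section of $BO(n)$ is the map $(w_1,w_2)$ to $K(\Z/2,1)\times K(\Z/2,2)$, so Theorem \ref{MainThm} and Proposition \ref{prop:EM} give the remaining case.
\end{proof}

\begin{thebibliography}{BFM}

\bibitem[At]{At} M.~F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. \textbf{19} (1968).

\bibitem[Bo]{Bo} A.~Borel, \emph{Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes}, T\^ohoku Math. J. \textbf{13} (1961).

\bibitem[BFM]{BFM} A.~Borel, R.~Friedman, and J.~W. Morgan, \emph{Almost commuting elements in compact Lie groups}, Mem. Amer. Math. Soc. \textbf{157} (2002).

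\bibitem[Ch]{Ch} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. \textbf{121} (1995).

\bibitem[Da]{Da} D.~Davis, \emph{The elliptic Grothendieck--Springer resolution as a simultaneous log resolution of algebraic stacks}, arXiv:1908.04140.

\bibitem[FM]{FM} R.~Friedman and J.~W. Morgan, \emph{Holomorphic principal bundles over elliptic curves II: the parabolic construction}, J. Differential Geom. \textbf{56} (2000).

\bibitem[Ga]{Ga} N.~Ganter, \emph{The elliptic Weyl character formula}, Compos. Math. \textbf{150} (2014).

\bibitem[GLP]{GLP} D.~Gepner, S.~Linskens, and L.~Pol, \emph{Global $2$-rings and genuine refinements}, arXiv:2407.05124.

\bibitem[GM]{GM} D.~Gepner and L.~Meier, \emph{On equivariant topological modular forms}, Compos. Math. \textbf{159} (2023).

\bibitem[Go]{Go} M.~Got\^o, \emph{A theorem on compact semi-simple groups}, J. Math. Soc. Japan \textbf{1} (1949).

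\bibitem[Gr]{Gr} I.~Grojnowski, \emph{Delocalised equivariant elliptic cohomology}, Elliptic cohomology, London Math. Soc. Lecture Note Ser. \textbf{342}, 2007.

\bibitem[Ho]{Ho} M.~Hochster, \emph{Contracted ideals from integral extensions of regular rings}, Nagoya Math. J. \textbf{51} (1973).

\bibitem[HL]{HL} M.~J. Hopkins and J.~Lurie, \emph{Ambidexterity in $K(n)$-local stable homotopy theory}, preprint, 2013.

\bibitem[LTY]{LTY} Y.-H. Lin, A.~Tominaga, and M.~Yamashita, \emph{Genuine $C_n$-equivariant TMF}, arXiv:2510.23602.

\bibitem[LY]{LY} Y.-H. Lin and M.~Yamashita, \emph{Topological elliptic genera I: the mathematical foundation}, arXiv:2412.02298.

\bibitem[Lo]{Lo} E.~Looijenga, \emph{Root systems and elliptic curves}, Invent. Math. \textbf{38} (1976).

\bibitem[Lu1]{Survey} J.~Lurie, \emph{A survey of elliptic cohomology}, Algebraic topology, Abel Symp. \textbf{4}, 2009.

\bibitem[Lu2]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

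\bibitem[Lu3]{EllIII} J.~Lurie, \emph{Elliptic cohomology III: tempered cohomology}, preprint, 2019.

\bibitem[Ma]{Ma} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. \textbf{291} (2016).

\bibitem[Me]{Me} E.~Meinrenken, \emph{Convexity for twisted conjugation}, Math. Res. Lett. \textbf{24} (2017).

\bibitem[RW]{RW} D.~C. Ravenel and W.~S. Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. \textbf{102} (1980).

\bibitem[Re]{Re} C.~Rezk, \emph{Classifying spaces for $1$-truncated compact Lie groups}, Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem[Sc]{Sc} C.~Schweigert, \emph{On moduli spaces of flat connections with non-simply connected structure group}, Nuclear Phys. B \textbf{492} (1997).

\bibitem[St]{St} V.~Stojanoska, \emph{Duality for topological modular forms}, Doc. Math. \textbf{17} (2012).

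\bibitem[Wi]{Wi} D.~Wigner, \emph{Algebraic cohomology of topological groups}, Trans. Amer. Math. Soc. \textbf{178} (1973).

\end{thebibliography}

\end{document}
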